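\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\bf R}}
\newcommand{\T}{{\bf T}}
\newcommand{\X}{{\bf X}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Existence of self-similar rupture solutions for\\
the thin film equation with van der Waals forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the thin film equation with van der Waals forces in two space dimensions
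has infinitely many axisymmetric backward self-similar solutions.
Such solutions were found numerically in 1999.
By transplanting the majorizing kernel of Ishige, Kawakami and Okabe to the linearized equation,
we also show that each of our solutions describes the rupture of a smooth periodic film
at a single point in finite time.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Consider the fourth-order degenerate parabolic equation
\begin{equation}
\label{eq:1.1}
\partial_t h+\cA(h)=0,\qquad
\cA(h):=\nabla\cdot(h^3\nabla\Delta h)+\Delta\log h,
\end{equation}
in $\R^2$ or in the torus $\T:=\R^2/(L{\bf Z})^2$, where $L>0$.
The unknown $h>0$ is the thickness of a viscous film on a solid plane,
driven by surface tension and by van der Waals attraction (see \cite{WD}).
A solution is said to rupture at time $T<\infty$ if $\inf h(\cdot,t)\to0$ as $t\to T$.
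The purpose of this paper is to prove that self-similar rupture occurs,
with the physical exponents and in the physical dimension.

We first describe what is known. Equation~\eqref{eq:1.1} is invariant under
\begin{equation}
\label{eq:1.2}
h(x,t)\mapsto\mu^{-\frac12}h(\mu x,\mu^{\frac52}t),\qquad\mu>0.
\end{equation}
The function
\begin{equation}
\label{eq:1.3}
\overline h(x,t):=|t|^{\frac15}H\big(|t|^{-\frac25}x\big),\qquad x\in\R^2,\ t<0,
\end{equation}
solves \eqref{eq:1.1} if and only if the profile $H=H(y)$ satisfies
\begin{equation}
\label{eq:1.4}
\frac25\,y\cdot\nabla H-\frac15H+\cA(H)=0\quad\mbox{in}\quad\R^2.
\end{equation}
It describes rupture at one point when $H$ is positive and $H(y)\sim A|y|^{1/2}$ at infinity for some $A>0$.
Numerical computations have led to the following picture.
\begin{itemize}
\item[(a)]
Zhang and Lister \cite{ZL} found a discrete family of radially symmetric profiles,
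and a similar family in one dimension.
Their simulations show rupture at the rate $(T-t)^{1/5}$.
\item[(b)]
Witelski and Bernoff \cite{WB1,WB2} computed these families and their spectra,
and found that generic rupture is described by the first radially symmetric profile.
\end{itemize}
For later numerical and formal studies see \cite{CDKTW,DTZFK,EF,TBT}.
The rigorous results are of a different kind.
Chou and Kwong \cite{CK} gave sufficient conditions for finite time rupture
for equations of this type in one dimension,
and Chou and Du \cite{CD} estimated the size of the rupture set.
Jiang and Ni \cite{JN} described the radially symmetric steady states.
To the best of our knowledge, it has remained open whether any of the profiles in (a) exists,
and no solution of \eqref{eq:1.1} has been proved to rupture at the rate $(T-t)^{1/5}$.

There are two difficulties.
Equation~\eqref{eq:1.4} has two exponentially growing modes at infinity, and both must be removed.
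Moreover, $\overline h$ is unbounded in space.
To produce a film of finite volume from it one has to control the linearized equation,
which has unbounded coefficients and no comparison principle.

For the second difficulty we use an idea of Ishige, Kawakami and Okabe \cite{IKO}.
Following the work of Galaktionov and Pohozaev \cite{GP},
they dominated the sign-changing fundamental solution of $\partial_t+(-\Delta)^m$
by a time-changed stable density $K$, which satisfies
\begin{equation}
\label{eq:1.5}
\int K(z-z',t-s)K(z',s)\,dz'\le CK(z,t),\qquad 0<s<t.
\end{equation}
This makes supersolution arguments available (see also \cite{IKO2}).
We compose $K$ with a change of variables adapted to the mobility $\overline h^3\sim|x|^{3/2}$.
The resulting kernel majorizes the linearized flow.
Away from the origin it does so uniformly up to the rupture time.
All our supremum estimates for the linearized equation come from this kernel.
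\vspace{3pt}

We turn to the statements. Set
$$
h_*(r):=A_*r^{\frac12},\qquad A_*:=(4/3)^{\frac14}.
$$
The first theorem gives the profiles.
\begin{theorem}
\label{Theorem:1.1}
For every sufficiently large integer $k$, equation~\eqref{eq:1.4} has a positive, smooth,
radially symmetric and radially increasing solution $H_k$ with the following properties.
\begin{itemize}
\item[{\rm (a)}]
There exist $A=A_k>0$ and positive constants $c$, $C_j$ such that $H=H_k$ satisfies
\begin{equation}
\label{eq:1.6}
\big|\partial_r^j\big(H(r)-Ar^{\frac12}\big)\big|\le C_j\exp\big(-cr^{\frac56}\big),
\qquad r\ge1,\ j=0,1,2,\dots.
\end{equation}
\item[{\rm (b)}]
The limit $\lim_{k\to\infty}e^{k\pi/\sqrt3}H_k(0)$ exists and is positive, and
$$
|H_k(r)-h_*(r)|\le CH_k(0)(1+r)^{\frac12},\qquad r\ge0,
$$
with $C$ independent of $k$. In particular, $A_k\to A_*$.
\end{itemize}
\end{theorem}
The second theorem shows that each profile is realized by periodic films.
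On $\T$ we write $|x|$ for the distance from the origin.
\begin{theorem}
\label{Theorem:1.2}
Let $H$ be a positive, smooth and radially symmetric solution of \eqref{eq:1.4}
satisfying \eqref{eq:1.6} with $A>0$.
Let $g\in C^\infty(\T\setminus\{0\})$ be positive and equal to $A|x|^{1/2}$ near the origin.
Then there exist $\sigma\in(1/2,3/4)$ and $C>0$ such that, for every sufficiently small $T>0$,
equation~\eqref{eq:1.1} has a solution $h\in C^\infty(\T\times[0,T))$ with the following properties,
where $\varrho:=|x|+(T-t)^{2/5}$.
\begin{itemize}
\item[{\rm (a)}]
$C^{-1}\varrho^{1/2}\le h(x,t)\le C\varrho^{1/2}$ in $\T\times[0,T)$.
\item[{\rm (b)}]
For $x$ in a fixed neighborhood of the origin, $0\le t<T$ and $|\alpha|\le4$,
$$
\big|\partial_x^\alpha\big(h(x,t)-\overline h(x,t-T)\big)\big|\le C\varrho^{\sigma-|\alpha|}.
$$
\item[{\rm (c)}]
$\|h(\cdot,0)-g\|_{W^{1,2}(\T)}\le CT^{1/5}$.
\end{itemize}
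In particular, $h$ ruptures at time $T$ and only at the origin, and
\begin{equation}
\label{eq:1.7}
\lim_{t\to T}\,(T-t)^{-\frac15}\min_{\T}h(\cdot,t)=\min_{\R^2}H,
\qquad
\lim_{t\to T}h(x,t)=A|x|^{\frac12}+O(|x|^\sigma).
\end{equation}
\end{theorem}
Combining the two theorems, we obtain:
\begin{corollary}
\label{Corollary:1.1}
Every positive function in $C^\infty(\T)$ is a limit in $W^{1,2}(\T)$ of smooth positive initial data
whose solutions rupture at a single point in finite time, at the rate $(T-t)^{1/5}$.
\end{corollary}
This applies also to flat films which are linearly stable.
\begin{remark}
{\rm
Theorem~\ref{Theorem:1.1} concerns large $k$, so it does not single out the first profile of \cite{ZL,WB2}.
We prove neither the stability of a profile nor the existence of one-dimensional profiles.
The initial data in Theorem~\ref{Theorem:1.2} are adjusted in finitely many directions.
}
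\end{remark}

For Theorem~\ref{Theorem:1.1} we match an inner and an outer family of solutions near the singular steady state $h_*$.
This scheme is known for second-order equations; see \cite{BB,BQ,CRS,Troy}.
We claim no priority for the formal picture behind it.
The idea of closing up a self-similar solution by adjusting its unstable modes is also known;
see \cite{CRS,LZ,Sto} for second-order flows
and \cite{GNZ} for a related construction for higher-order semilinear equations.

The paper has four more sections.
Section~2 contains classical facts on linear equations, the kernel $K$ and our function spaces.
Theorem~\ref{Theorem:1.1} is proved in Section~3.
Section~4 builds the majorizing kernel for the linearized equation.
In Section~5 we use it to prove Theorem~\ref{Theorem:1.2} and Corollary~\ref{Corollary:1.1}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
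We write $\jx:=(1+|x|^2)^{1/2}$ and $D:=r\,d/dr$, and $B(x,R)$ is the open ball of center $x$ and radius $R$.
The positive constants $c$ and $C$ may change at each occurrence,
and $f\asymp g$ means $cg\le f\le Cg$.

\subsection{Linear parabolic equations of fourth order}
For a space-time cylinder $Q$ set
$$
|u|_{0;Q}:=\sup_Q|u|+\sup_{Q\times Q}\frac{|u(x,t)-u(x',t')|}{|x-x'|^{1/2}+|t-t'|^{1/8}},
\qquad
|u|_{4;Q}:=|\partial_tu|_{0;Q}+\sum_{|\alpha|\le4}|\partial_x^\alpha u|_{0;Q}.
$$
We call $\cL'=\partial_t+\sum_{|\alpha|\le4}a_\alpha(z,t)\partial_z^\alpha$ \emph{admissible}
if its coefficients are real and smooth, they and all their derivatives are bounded, and
$\sum_{|\alpha|=4}a_\alpha\xi^\alpha\ge c|\xi|^4$.
We use the following classical facts on time intervals of length at most $2$
(see \cite{E}, \cite[Chapter~9]{F} and \cite{So}).
The constants depend only on the bounds in the definition of admissibility and on the spatial domain.
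\begin{itemize}
\item[(P1)]
An admissible operator in $\R^2\times[t_0,t_1]$ has a fundamental solution $\Gamma$ with
$$
|\partial_z^\alpha\Gamma(z,t;z',s)|\le C(t-s)^{-\frac{2+|\alpha|}4}
\exp\Big(-c\,|z-z'|^{\frac43}(t-s)^{-\frac13}\Big),\qquad|\alpha|\le3.
$$
Let $f$ and $F$ be continuous and of polynomial growth,
and let $F$ be locally H\"older continuous in $z$, uniformly in $t$.
Then the problem $\cL'u=F$, $u(t_0)=f$ has exactly one classical solution of polynomial growth.
It is given by Duhamel's formula.
\item[(P2)]
Let $0<\tau\le2$, $Q=B(0,1/2)\times[-\tau,0]$ and $Q'=B(0,1/4)\times[-\min\{\tau,1\},0]$.
A bounded classical solution of $\cL'u=F$ in $Q$ satisfies
$$
|u|_{4;Q'}\le C\Big(|F|_{0;Q}+\sup_Q|u|+\|u(-\tau)\|_{C^5(B(0,1/2))}\Big).
$$
The last term can be omitted if $\tau=2$.
\item[(P3)]
If $Q=\T\times[-T,0)$ and $|F|_{0;Q}<\infty$, then the problem $\cL'u=F$, $u(-T)=0$
has a unique solution with $|u|_{4;Q}\le C|F|_{0;Q}$.
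\end{itemize}
Let $Q=\Omega\times[-T,0)$, where $\Omega$ is a fixed annulus and $T\le1$. If $u(-T)=0$ in $\Omega$, then
\begin{equation}
\label{eq:2.1}
\sum_{|\alpha|\le3}|\partial_x^\alpha u|_{0;Q}\le CT^{\frac18}|u|_{4;Q}.
\end{equation}
Indeed, $\|u(t)\|_{C^4}\le CT^{1/8}|u|_{4;Q}$, and interpolation between $C^0$ and $C^4$ gives
$\|u(t)-u(t')\|_{C^3}\le C|t-t'|^{1/4}|u|_{4;Q}$.

\subsection{The kernel $K$}
Fix $\theta:=9/5$. Let $G_\theta(\cdot,t)$ be the probability density on $\R^2$
with Fourier transform $e^{-t|\xi|^\theta}$. As in \cite[Section~4]{IKO}, set
$$
K(z,t):=G_\theta\big(z,t^{\frac\theta4}\big).
$$
By \cite[Section~2.2 and Theorem~4.1]{IKO}, the kernel $K$ satisfies \eqref{eq:1.5} and
\begin{equation}
\label{eq:2.2}
K(z,t)\asymp t^{-\frac12}\big(1+t^{-\frac14}|z|\big)^{-2-\theta},\qquad z\in\R^2,\ t>0.
\end{equation}

\subsection{Weighted spaces}
Let $\Omega=\R^2$ or $\T$, and let $0<T\le1$ and $\sigma>0$. We regard functions on $\T$ as periodic functions. Set
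$$
\rho(x,t):=|x|+|t|^{\frac25}.
$$
For $(x_0,t_0)\in\Omega\times(-T,0)$ and $\rho_0:=\rho(x_0,t_0)$, consider the rescaled function
$$
\widetilde u(x,t):=u\big(x_0+\rho_0x,\,t_0+\rho_0^{\frac52}t\big)
$$
on the cylinder $Q_0:=\{(x,t):|x|<1/4,\ -1\le t\le0,\ t_0+\rho_0^{5/2}t\ge-T\}$.
Note that $\widetilde\rho\asymp\rho_0$ for $|x|<1/2$ and $-2\le t\le0$.
We denote by $X(\Omega,T)$ and $Y(\Omega,T)$ the Banach spaces of functions on $\Omega\times[-T,0)$ with the norms
$$
\|\phi\|_X:=\sup_{(x_0,t_0)}\rho_0^{-\sigma}|\widetilde\phi|_{4;Q_0},
\qquad
\|F\|_Y:=\sup_{(x_0,t_0)}\rho_0^{\frac52-\sigma}|\widetilde F|_{0;Q_0}.
$$
On a bounded region at a positive distance from $x=0$, they are equivalent to $|\cdot|_4$ and $|\cdot|_0$, uniformly in $T$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem~\ref{Theorem:1.1}}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
For radially symmetric functions, equation~\eqref{eq:1.4} is equivalent to
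\begin{equation}
\label{eq:3.1}
\Delta H=\frac1{3H^3}-P,\qquad H^3DP=J,\qquad DJ=\frac25r^2\Big(D-\frac12\Big)H.
\end{equation}
Here $P$ is the pressure and $J$ measures the flux.
We regard \eqref{eq:3.1} as a first-order system for $\X:=(H,DH,P,J)$.
Since $\Delta h_*=h_*^{-3}/3$, it has the solution $\X_*:=(h_*,Dh_*,0,0)$.

Set $\omega:=\sqrt3/2$. Since $h_*^{-4}=\omega^2r^{-2}$, the linearization at $\X_*$ is
\begin{equation}
\label{eq:3.2}
r^{-2}(D^2+\omega^2)\phi=-\Pi,\qquad h_*^3D\Pi=I,\qquad DI=\frac25r^2\Big(D-\frac12\Big)\phi.
\end{equation}
We write $\X[\phi]:=(\phi,D\phi,\Pi,I)$. Eliminating $\Pi$ and $I$, we get
\begin{equation}
\label{eq:3.3}
\Big(D-\frac12\Big)(D-2)(D^2+\omega^2)\phi+\frac2{5A_*^3}\,r^{\frac52}\Big(D-\frac12\Big)\phi=0.
\end{equation}
The function $r^{1/2}$ solves \eqref{eq:3.3}. The Frobenius method gives the further solutions
$$
\Phi_0(r)=r^2E_0\big(r^{\frac52}\big),\qquad\Phi(r)=r^{i\omega}E\big(r^{\frac52}\big),
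\qquad E_0(0)=-\frac4{19},\quad E(0)=1,
$$
where $E_0$ and $E$ are power series and $E_0$ is real.
The ratio of the $n$-th coefficient to the preceding one is $O(n^{-3})$.
Hence $E_0$ and $E$ are entire functions of order at most $1/3$.
The functions $r^{1/2}$, $\Phi_0$, $\re\Phi$ and $\operatorname{Im}\Phi$ form a basis of the real solutions.
As $r\to0$, the component $\Pi$ tends to $1$ for $\Phi_0$ and to $0$ for $\Phi$.

\subsection{Outer solutions}
\begin{lemma}
\label{Lemma:3.1}
There exists a nontrivial real solution $\phi_\infty$ of \eqref{eq:3.3},
with $\phi_\infty$ and $D\phi_\infty$ tending to $0$ at infinity, such that the following holds.
For any $r_0>0$ and for $(A,b)$ near $(A_*,0)$, system~\eqref{eq:3.1} has a solution
$\X^{\rm out}(\cdot\,;A,b)$ on $[r_0,\infty)$ which satisfies \eqref{eq:1.6} for large $r$ and
$$
|H-h_*|+|DH-Dh_*|\le C(|A-A_*|+|b|)\,r^{\frac12},\qquad r\ge r_0.
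$$
The vector $\X^{\rm out}(r_0;A,b)$ is of class $C^1$ in $(A,b)$.
At $(A_*,0)$ it equals $\X_*(r_0)$, and its partial derivatives are $\X[r^{1/2}](r_0)$ and $\X[\phi_\infty](r_0)$.
\end{lemma}
{\bf Proof.}
Set $H=r^{1/2}a$. Then \eqref{eq:3.1} becomes
\begin{equation}
\label{eq:3.4}
DJ=\frac25r^{\frac52}Da,\qquad
J=-\frac{Da}a-\frac12-a^3\Big(D-\frac32\Big)\Big(D+\frac12\Big)^2a.
\end{equation}
In particular, every positive constant $a$ is a solution.
We have $DJ=-a^3D^4a-3a^2Da\,D^3a+\cdots$.
Each omitted term is a smooth function of $a$ times one or two factors $D^ja$, $j\ge1$, of total order at most $3$.

Let $\tau:=r^{5/6}$, so that $D=\frac56\tau\partial_\tau$, and let $Z:=(\partial_\tau a,\partial_\tau^2a,\partial_\tau^3a)$.
Dividing \eqref{eq:3.4} by $\tau^4a^3$, we obtain
$$
\partial_\tau^4a+\frac25\Big(\frac65\Big)^3a^{-3}\partial_\tau a
=-3a^{-1}\partial_\tau a\,\partial_\tau^3a+\tau^{-1}R(\tau^{-1},a,Z),
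$$
where $R$ is smooth for $a>0$ and vanishes at $Z=0$. This can be written as
\begin{equation}
\label{eq:3.5}
\partial_\tau Z=MZ+N(\tau^{-1},a,Z)Z,\qquad N(0,A_*,0)=0,
\end{equation}
with a smooth matrix function $N$.
The constant matrix $M$ has the eigenvalues $-\kappa$ and $\kappa e^{\pm i\pi/3}$,
where $\kappa^3=\frac25(\frac65)^3A_*^{-3}$.

Let $v$ be a real eigenvector for $-\kappa$, and let $\pi_-$ and $\pi_+$ be the stable and unstable projections of $M$.
Setting $a(\tau):=A-\int_\tau^\infty Z_1\,ds$, we consider the equation
$$
Z(\tau)=be^{-\kappa(\tau-\tau_0)}v+\int_{\tau_0}^\tau e^{(\tau-s)M}\pi_-NZ\,ds
-\int_\tau^\infty e^{(\tau-s)M}\pi_+NZ\,ds
$$
in the space of continuous functions with the norm $\sup_{\tau\ge\tau_0}e^{\kappa(\tau-\tau_0)/2}|Z(\tau)|$.
The right-hand side is a $C^1$ map of $(Z,A,b)$ near $(0,A_*,0)$.
Its derivative in $Z$ at this point has norm $O(\tau_0^{-1})$.
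We fix $\tau_0$ large. The implicit function theorem then gives a $C^1$ family of solutions, with $Z=0$ when $b=0$.
By \eqref{eq:3.5} all derivatives of $Z$ decay exponentially, and this gives \eqref{eq:1.6} for large $r$.

At $(A_*,0)$ we have $\partial_AH=r^{1/2}$.
The function $\phi_\infty:=\partial_bH$ solves \eqref{eq:3.3} and decays together with $D\phi_\infty$.
It is nontrivial because $\pi_-\partial_bZ(\tau_0)=v$.
Finally, we extend the solutions to $[r_0,\infty)$ by smooth dependence on initial values.
$\Box$

\begin{lemma}
\label{Lemma:3.2}
Write $\phi_\infty=c_1r^{1/2}+c_0\Phi_0+\re(B_\infty\Phi)$ with $c_0,c_1\in\R$ and $B_\infty\in{\bf C}$.
Then $B_\infty\ne0$.
\end{lemma}
{\bf Proof.}
Assume that $B_\infty=0$. Then $(D-\frac12)\phi_\infty=c_0r^2E_1(r^{5/2})$,
where $E_1$ is entire of order at most $1/3$ and $E_1(0)\ne0$.
Thus $c_0E_1$ tends to $0$ along the positive real axis.
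By the Phragm\'en--Lindel\"of theorem, an entire function of order less than $1/2$
which is bounded on a half-line is constant.
Hence $c_0=0$ and $\phi_\infty=c_1r^{1/2}$.
This is impossible, since $\phi_\infty$ is nontrivial and decays.
$\Box$

\subsection{Inner solutions}
Let $U$ be the radially symmetric solution of $\Delta U=U^{-3}/3$ with $U(0)=1$,
and set $U_\lambda(r):=\lambda^{1/2}U(r/\lambda)$ for $\lambda>0$.
The oscillation of $U$ around $h_*$ is classical (cf.\ \cite{JN,JL}).
We include a proof in the form we need.
\begin{lemma}
\label{Lemma:3.3}
We have $U\ge1$, $U\asymp(1+r)^{1/2}$ and $DU\asymp r^2(1+r)^{-3/2}$.
There exists $B\in{\bf C}\setminus\{0\}$ such that
\begin{equation}
\label{eq:3.6}
D^j\big(U-h_*-\re(Br^{i\omega})\big)=O\big(r^{-\frac12}\big)\quad\mbox{as}\quad r\to\infty,\qquad j=0,1.
\end{equation}
Furthermore, every radially symmetric $C^2$ function $\psi$ with $\psi(0)=0$ satisfies
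\begin{equation}
\label{eq:3.7}
|\psi(r)|+|D\psi(r)|\le Cr^2\sup_{B(0,r)}\big|\Delta\psi+U_\lambda^{-4}\psi\big|,
\end{equation}
where $C$ is independent of $\lambda$ and $r$.
\end{lemma}
{\bf Proof.}
Since $DU=\frac13\int_0^r\tau U^{-3}\,d\tau$, the solution is global and increasing.
The function $v(s):=U(e^s)/h_*(e^s)$ satisfies
$$
v''+v'+\frac14(v-v^{-3})=0.
$$
The energy $\frac12v'^2+\frac18(v^2+v^{-2})$ has derivative $-v'^2$.
By LaSalle's principle, $(v,v')\to(1,0)$ as $s\to\infty$.
The convergence is exponential, since the eigenvalues at this point are $-\frac12\pm i\omega$.

Now $V:=e^{s/2}(v-1)$ satisfies $V''+\omega^2V=q_1(s)V$ with $|q_1|\le C|v-1|$ for $s\ge0$.
Since $q_1$ is integrable and $V\not\equiv0$, Gronwall's inequality gives $|V|+|V'|\asymp1$ for $s\ge0$.
Hence $q_1=O(e^{-s/2})$.
As $U-h_*=A_*V$, variation of constants yields \eqref{eq:3.6} with $B\ne0$.
The bounds on $U$ and $DU$ follow.

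By scaling it suffices to prove \eqref{eq:3.7} for $\lambda=1$.
In the variable $s=\log r$, the equation $\Delta\psi+U^{-4}\psi=f$ reads
$$
\psi''+q(s)\psi=e^{2s}f,\qquad q(s):=e^{2s}U(e^s)^{-4}.
$$
Here $q=O(e^{2s})$ for $s\le0$ and $q=\omega^2+O(e^{-s/2})$ for $s\ge0$.
Applying Gronwall's inequality on each half-line,
we see that the propagator of the homogeneous equation from $s'$ to $s\ge s'$ has norm at most $C(1+s-s')$.
Since $|\psi|+|\psi'|=O(e^{2s})$ as $s\to-\infty$, we obtain
$$
|\psi(s)|+|\psi'(s)|\le C\int_{-\infty}^s(1+s-s')e^{2s'}|f|\,ds'.
$$
This implies \eqref{eq:3.7}, and Lemma~\ref{Lemma:3.3} is proved.
$\Box$
\vspace{5pt}

For $0<\lambda\le1/2$ and $d\in\R$, set $\epsilon:=\lambda^{1/2}$.
Let $\X^{\rm in}(\cdot\,;\lambda,d)$ be the solution of \eqref{eq:3.1} defined by
\begin{equation}
\label{eq:3.8}
\begin{split}
H(r)&=\epsilon+\int_0^r\tau\log\frac r\tau\,\Big(\frac1{3H^3}-P\Big)\,d\tau,\\
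P(r)&=\epsilon d+\int_0^r\frac J{\tau H^3}\,d\tau,
\qquad
J(r)=\frac25\int_0^r\tau\Big(D-\frac12\Big)H\,d\tau.
\end{split}
\end{equation}
For small $r$ this system is solved by contraction for $(H,P)\in C^1\times C^0$,
and the solution depends continuously on $(\lambda,d)$.
By elliptic regularity, $H$ is a smooth solution of \eqref{eq:1.4} near the origin of $\R^2$.
\begin{lemma}
\label{Lemma:3.4}
For any $d_*>0$ there exists $r_0\in(0,1/2)$ such that, for $|d|\le d_*$,
the solution $\X^{\rm in}$ exists on $[0,r_0]$ and satisfies $H\ge U_\lambda/2$ and
\begin{equation}
\label{eq:3.9}
|H-U_\lambda|+|DH-DU_\lambda|\le C\epsilon r^2.
\end{equation}
Furthermore, as $\lambda\to0$,
\begin{equation}
\label{eq:3.10}
\epsilon^{-1}\big(\X^{\rm in}(r_0;\lambda,d)-\X_*(r_0)\big)
=\X\big[\re(B\lambda^{-i\omega}\Phi)+d\,\Phi_0\big](r_0)+o(1)
\end{equation}
uniformly for $|d|\le d_*$.
\end{lemma}
{\bf Proof.}
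Write $H=U_\lambda+\epsilon\psi$, $P=\epsilon\Pi$ and $J=\epsilon I$.
By Lemma~\ref{Lemma:3.3},
$$
U_\lambda\ge\epsilon,\qquad U_\lambda\asymp(r+\lambda)^{\frac12},\qquad
\Big|\Big(D-\frac12\Big)U_\lambda\Big|\le C\epsilon.
$$
Assume that $|\psi|+|D\psi|\le r$ on $[0,r_1]$, where $r_1\le r_0<1/2$.
This is true for small $r_1$, since $|\psi|+|D\psi|=O(r^2)$ at the origin.
On this interval $H\ge U_\lambda/2$, and \eqref{eq:3.8} gives
\begin{equation}
\label{eq:3.11}
|I|\le Cr^2,\qquad|\Pi-d|\le Cr^{\frac12}.
\end{equation}
By the first equation in \eqref{eq:3.1},
$$
\big|\Delta\psi+U_\lambda^{-4}\psi\big|\le|\Pi|+C\epsilon\psi^2U_\lambda^{-5}\le d_*+C.
$$
Then \eqref{eq:3.7} implies that $|\psi|+|D\psi|\le C(1+d_*)r^2$.
This is at most $r/2$ if $r_0$ is small, independently of $\lambda$.
By continuation, the solution exists on $[0,r_0]$ and satisfies \eqref{eq:3.9} and \eqref{eq:3.11} there.

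To prove \eqref{eq:3.10}, take any sequence with $\lambda\to0$, $\lambda^{-i\omega}\to e^{i\Theta}$ and $d\to d_0$.
By \eqref{eq:3.6},
$$
\epsilon^{-1}(U_\lambda-h_*)=\re\big(B\lambda^{-i\omega}r^{i\omega}\big)+O\big((\lambda/r)^{\frac12}\big),\qquad r\ge\lambda,
$$
and the same holds after applying $D$.
Hence $\epsilon^{-1}(\X^{\rm in}-\X_*)$ is bounded on compact subsets of $(0,r_0]$,
and it satisfies \eqref{eq:3.2} there up to errors $O(\epsilon)$.
A subsequence converges locally uniformly to $\X[\phi]$ for a solution $\phi$ of \eqref{eq:3.3}.
By \eqref{eq:3.9} we have $\phi-\re(Be^{i\Theta}\Phi)=O(r^2)$ as $r\to0$,
so this difference is a multiple of $\Phi_0$.
By \eqref{eq:3.11} the component $\Pi$ of $\X[\phi]$ tends to $d_0$, so the multiple is $d_0$.
Since the sequence was arbitrary, \eqref{eq:3.10} follows.
$\Box$

\subsection{Matching}
{\bf Proof of Theorem~\ref{Theorem:1.1}.}
For $p=(\Theta,d,a_1,a_2)\in\R^4$ set
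$$
{\mathcal F}(p):=\re(Be^{i\Theta}\Phi)+d\,\Phi_0-a_1r^{\frac12}-a_2\phi_\infty.
$$
This is a smooth map into the four-dimensional space of real solutions of \eqref{eq:3.3}.
By Lemmas~\ref{Lemma:3.2} and \ref{Lemma:3.3} it has a zero $p_*$, given by
$$
a_2=|B|/|B_\infty|,\qquad Be^{i\Theta}=a_2B_\infty,\qquad d=a_2c_0,\qquad a_1=-a_2c_1.
$$
The partial derivatives of ${\mathcal F}$ at $p_*$ are
$a_2\re(iB_\infty\Phi)$, $\Phi_0$, $-r^{1/2}$ and $-\phi_\infty$.
They are linearly independent, because $B_\infty$ and $iB_\infty$ are linearly independent over $\R$.

Take $d_*$ larger than $|p_*|+1$, and let $r_0$ be as in Lemma~\ref{Lemma:3.4}.
For large $k$ and $|p-p_*|\le1$ set
$$
\lambda:=\exp\Big(-\frac{\Theta+k\pi}\omega\Big),\qquad\epsilon_k:=(-1)^k\lambda^{\frac12},
$$
$$
{\mathcal F}_k(p):=\epsilon_k^{-1}\Big(\X^{\rm in}\big(r_0;\lambda,(-1)^kd\big)
-\X^{\rm out}\big(r_0;A_*+\epsilon_ka_1,\epsilon_ka_2\big)\Big).
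$$
The maps ${\mathcal F}_k$ are continuous.
Since $\lambda^{-i\omega}=(-1)^ke^{i\Theta}$, Lemmas~\ref{Lemma:3.1} and \ref{Lemma:3.4} show that
${\mathcal F}_k(p)\to\X[{\mathcal F}(p)](r_0)$ uniformly.
The limit has a nondegenerate zero at $p_*$, since $\phi\mapsto\X[\phi](r_0)$ is an isomorphism.
By the Brouwer degree, for large $k$ the map ${\mathcal F}_k$ has a zero $p_k$, and we can choose $p_k\to p_*$.

For $p=p_k$ the inner and outer solutions agree at $r_0$.
They define a positive smooth solution $H_k$ of \eqref{eq:1.4} which satisfies \eqref{eq:1.6}.
If $\Theta_k$ is the first component of $p_k$, then
$$
H_k(0)=\lambda^{\frac12}=\exp\Big(-\frac{\Theta_k+k\pi}{\sqrt3}\Big).
$$
Since $U-h_*$ is bounded, this together with \eqref{eq:3.9} and Lemma~\ref{Lemma:3.1} gives assertion~(b).
Finally, $DU_\lambda\ge cr^2$ on $[0,r_0]$ and $Dh_*=h_*/2$.
The same estimates therefore give $DH_k>0$ for $r>0$ when $k$ is large.
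This completes the proof of Theorem~\ref{Theorem:1.1}.
$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Majorizing kernel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
From now on $H$ is as in Theorem~\ref{Theorem:1.2} and $\overline h$ is given by \eqref{eq:1.3}.
By \eqref{eq:1.6},
\begin{equation}
\label{eq:4.1}
\overline h\asymp\rho^{\frac12},\qquad
|\partial_t^k\partial_x^\alpha\overline h|\le C_{k,\alpha}\,\rho^{\frac12-|\alpha|-\frac52k}
\quad\mbox{in}\quad\R^2\times(-\infty,0).
\end{equation}
Moreover, for $|x|\ge1/2$, all derivatives of $\overline h-A|x|^{1/2}$ vanish faster than any power of $|t|$ as $t\to0$.
The linearization of \eqref{eq:1.1} at $\overline h$ is
$$
\cL\phi:=\partial_t\phi+\nabla\cdot\big(\overline h^3\nabla\Delta\phi+3\overline h^2\phi\,\nabla\Delta\overline h\big)
+\Delta\big(\phi/\overline h\big)
=\partial_t\phi+\sum_{|\alpha|\le4}a_\alpha\partial_x^\alpha\phi.
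$$
Its principal part is $\overline h^3\Delta^2$, and \eqref{eq:4.1} gives
\begin{equation}
\label{eq:4.2}
|\partial_t^k\partial_x^\beta a_\alpha|\le C_{k,\beta}\,\rho^{|\alpha|-\frac52-|\beta|-\frac52k}.
\end{equation}
By \eqref{eq:1.2}, if $\cL\phi=F$, then
\begin{equation}
\label{eq:4.3}
\cL\big[\phi(\mu x,\mu^{\frac52}t)\big]=\mu^{\frac52}F(\mu x,\mu^{\frac52}t),\qquad\mu>0.
\end{equation}

Let $\chi_0$ be a smooth function with $0\le\chi_0\le1$, $\chi_0=0$ for $|x|\le1/2$ and $\chi_0=1$ for $|x|\ge1$. Set
$$
\cL_\infty:=\chi_0\cL+(1-\chi_0)(\partial_t+\Delta^2).
$$
This operator equals $\cL$ for $|x|\ge1$ and does not degenerate as $t\to0$.
We define
$$
\Psi(x):=\jx^{-\frac38}x,\qquad
[S_K(t)f](x):=\int_{\R^2}K\big(\Psi(x)-\Psi(x'),t\big)f(x')\det\nabla\Psi(x')\,dx'.
$$
The next theorem takes the place of the comparison principle.
\begin{theorem}
\label{Theorem:4.1}
Let $-1<t_1<0$, and let $\cL'$ be $\cL$ or $\cL_\infty$.
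\begin{itemize}
\item[{\rm (a)}]
Let $f$ be continuous in $\R^2$.
Let $F$ be continuous in $\R^2\times[-1,t_1]$ and locally H\"older continuous in $x$, uniformly in $t$.
Assume that $|f|+|F|=O(\jx)$.
Then the problem $\cL'\phi=F$, $\phi(-1)=f$ has a unique classical solution with $\phi=O(\jx)$.
\item[{\rm (b)}]
Let $\phi=O(\jx)$ be continuous in $\R^2\times[-1,t_1]$ and solve $\cL'\phi=F$ for $t>-1$,
where $F$ is as in {\rm (a)} on every interval $[t',t_1]$ with $t'>-1$. Then
\begin{equation*}
\begin{split}
\jx^{\frac38|\alpha|}|\partial_x^\alpha\phi(t)|
&\le C(t+1)^{-\frac{|\alpha|}4}S_K(t+1)|\phi(-1)|\\
&\qquad+C\int_{-1}^t(t-s)^{-\frac{|\alpha|}4}S_K(t-s)|F(s)|\,ds
\end{split}
\end{equation*}
for $|\alpha|\le3$ and $-1<t\le t_1$. If $\cL'=\cL_\infty$, then $C$ is independent of $t_1$.
\item[{\rm (c)}]
Set $w(x,t):=K(\Psi(x),t+2)$. Then $w\asymp\jx^{-19/8}$ for $-1\le t\le0$, and
$$
S_K(t-s)1=1,\qquad S_K(t-s)\langle\cdot\rangle\le C\jx,\qquad S_K(t-s)w(s)\le Cw(t)
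$$
for $-1\le s<t\le0$.
\end{itemize}
\end{theorem}
{\bf Proof.}
The map $\Psi$ is a diffeomorphism of $\R^2$, and
$$
\nabla\Psi(x)=\jx^{-\frac38}\Big({\rm Id}-\frac38\,\frac{x\otimes x}{\jx^2}\Big),
\qquad\langle\Psi(x)\rangle\asymp\jx^{\frac58}.
$$
In the variable $z=\Psi(x)$ we have, for $\alpha\ne0$,
\begin{equation}
\label{eq:4.4}
\partial_x^\alpha=\sum_{1\le|\beta|\le|\alpha|}c_{\alpha\beta}\,\partial_z^\beta,
\qquad
|\partial_x^\gamma c_{\alpha\beta}|\le C_\gamma\jx^{\frac58|\beta|-|\alpha|-|\gamma|}.
\end{equation}
For $-1\le t\le t_1$ we have $\rho\asymp\jx$.
By \eqref{eq:4.2} and \eqref{eq:4.4}, the coefficient of $\partial_z^\beta$ in $\cL$ is
$O(\jx^{\frac58|\beta|-\frac52})$, which is bounded for $|\beta|\le4$.
Its derivatives are bounded too, since each $z$-derivative gains a factor $\jx^{-5/8}$.
The principal symbol is $\overline h^3|(\nabla\Psi)\xi|^4\asymp|\xi|^4$.
Thus $\cL$ is admissible in the variables $(z,t)$.
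The same is true for $\cL_\infty$ with bounds independent of $t_1$,
because $\rho\asymp\jx$ for $|x|\ge1/2$ and $-1\le t<0$.

Comparing (P1) with \eqref{eq:2.2}, we find that the fundamental solution of $\cL'$ satisfies
\begin{equation}
\label{eq:4.5}
|\partial_z^\beta\Gamma(z,t;z',s)|\le C(t-s)^{-\frac{|\beta|}4}K(z-z',t-s),\qquad|\beta|\le3.
\end{equation}

We next prove (c). The first identity holds since $K(\cdot,t)$ is a probability density.
Since $\theta>8/5$, \eqref{eq:2.2} gives $\int K(z,t)|z|^{8/5}\,dz\le C$ for $t\le1$.
Together with $\jx\asymp\langle z\rangle^{8/5}$ this proves the second estimate.
The third is \eqref{eq:1.5}, and the size of $w$ follows from \eqref{eq:2.2}.

Assertion~(a) follows from (P1), \eqref{eq:4.5} and (c).
For (b), apply Duhamel's formula from the time $t'>-1$.
Use \eqref{eq:4.5} and $|c_{\alpha\beta}|\le C\jx^{-3|\alpha|/8}$, and then let $t'\to-1$.
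Theorem~\ref{Theorem:4.1} is proved.
$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Existence of rupturing solutions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Solvability of the linearized equation}
We construct a right inverse of $\cL$ whose values are smaller than $\overline h$ near $(x,t)=(0,0)$.
\begin{proposition}
\label{Proposition:5.1}
There exist $\sigma\in(1/2,3/4)$, $R_0>0$ and $C>0$ with the following property.
For $0<T\le1$ there is a linear operator $\cT:Y(\R^2,T)\to X(\R^2,T)$ such that
$$
\cL\cT F=F,\qquad\|\cT F\|_X\le C\|F\|_Y,\qquad
[\cT F](\cdot,-T)\in C_0^\infty\big(B(0,R_0T^{\frac25})\big).
$$
\end{proposition}
{\bf Proof.}
By \eqref{eq:4.3} it suffices to consider $T=1$.
Let $\cB$ be the Banach space of continuous functions on $\R^2$ with the norm $\|f\|:=\sup|f(x)|/\jx$.
The closure $\cB_0$ of $C_0^\infty(\R^2)$ in $\cB$ consists of the functions which are $o(\jx)$ at infinity.
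Fix a smooth function $\chi$ with $0\le\chi\le1$, $\chi=0$ for $|x|\le1$ and $\chi=1$ for $|x|\ge2$.
\vspace{3pt}

\noindent
\emph{Step 1: the rescaled solution map.}
Let $0<\delta<1$ and $f\in\cB$.
Let $u$ and $u_\infty$ solve $\cL u=0$ and $\cL_\infty u_\infty=0$ with the value $f$ at $t=-1$. Set
$$
[\cM f](y):=u\big(\delta y,-\delta^{\frac52}\big),\qquad
[\cM_0f](y):=(\chi u_\infty)\big(\delta y,-\delta^{\frac52}\big).
$$
By Theorem~\ref{Theorem:4.1}, $|u_\infty|\le C\|f\|\jx$ with $C$ independent of $\delta$.
Since $\jx\le2|x|$ on the support of $\chi$, we get $\|\cM_0\|\le C\delta$.
We fix $\delta$ so small that
\begin{equation}
\label{eq:5.1}
\|\cM_0\|<\delta^{\frac34}.
\end{equation}
From now on the constants may depend on $\delta$.

The function $v:=u-\chi u_\infty$ satisfies $\cL v=-[\cL,\chi]u_\infty$ and $v(-1)=(1-\chi)f$.
The commutator is of third order and is supported in $1\le|x|\le2$.
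Hence Theorem~\ref{Theorem:4.1} gives
$$
|v(-1)|\le C\|f\|\,w(-1),\qquad|\cL v(t)|\le C\|f\|(t+1)^{-\frac34}w(t).
$$
Applying assertions~(b) and (c) of the same theorem to $v$, we obtain
$$
|v(t)|\le C\|f\|\,w(t),\qquad-1\le t\le-\delta^{\frac52}.
$$
In addition, $\nabla u$ and $\nabla u_\infty$ are locally bounded by $C\|f\|$ at $t=-\delta^{5/2}$.
By the Ascoli--Arzel\`a theorem, $\cM-\cM_0$ is a compact operator from $\cB$ into $\cB_0$.

If $f$ has compact support, then $|u|\le C_fw$ by Theorem~\ref{Theorem:4.1}.
Thus $\cM\cB_0\subset\cB_0$, and it follows from \eqref{eq:5.1} that
\begin{equation}
\label{eq:5.2}
{\rm dist}(\cM f,\cB_0)\le\delta^{\frac34}\,{\rm dist}(f,\cB_0),\qquad f\in\cB.
\end{equation}

By \eqref{eq:5.1} and compactness, the part of the spectrum of $\cM$ in $\{|\mu|\ge\delta^{3/4}\}$
consists of finitely many eigenvalues of finite algebraic multiplicity.
Choose $\sigma\in(1/2,3/4)$ so that the circle $|\mu|=\delta^\sigma$ does not meet the spectrum.
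Let $\cP$ be the Riesz projection for the part outside this circle.
It is real and has finite rank, and $\cM$ is invertible on $\cP\cB$.
For some $\nu\in(0,1)$ we have
\begin{equation}
\label{eq:5.3}
\|\cM^j(1-\cP)\|\le C(\nu\delta^\sigma)^j,\qquad
\|\cM^{-j}\cP\|\le C(\nu\delta^{-\sigma})^j,\qquad j\ge0.
\end{equation}
For $f\in\cP\cB$, apply \eqref{eq:5.2} $j$ times to $\cM^{-j}f$.
This gives ${\rm dist}(f,\cB_0)\le C\delta^{(3/4-\sigma)j}\|f\|\to0$.
Thus $\cP\cB\subset\cB_0$, and $\cP$ maps $C_0^\infty(\R^2)$ onto the finite-dimensional space $\cP\cB$.
We fix a finite-dimensional space ${\mathcal E}\subset C_0^\infty(\R^2)$ which $\cP$ maps bijectively onto $\cP\cB$.
Take $R_0$ with ${\mathcal E}\subset C_0^\infty(B(0,R_0))$.
\vspace{3pt}

\noindent
\emph{Step 2: choice of the initial data.}
Let $\|F\|_Y\le1$. For $f_0\in{\mathcal E}$, let $\phi$ solve $\cL\phi=F$ in $\R^2\times[-1,0)$ with $\phi(-1)=f_0$.
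For $j\ge0$ set
$$
\phi_j(x,t):=\phi\big(\delta^jx,\delta^{\frac52j}t\big),\qquad f_j:=\phi_j(\cdot,-1).
$$
By \eqref{eq:4.3},
\begin{equation}
\label{eq:5.4}
\cL\phi_j=F_j,\qquad|F_j|\le\delta^{j\sigma}\rho^{\sigma-\frac52}.
\end{equation}
Theorem~\ref{Theorem:4.1} gives $f_{j+1}=\cM f_j+g_j$,
where $g_j$ depends only on $F$, linearly, and $\|g_j\|\le C\delta^{j\sigma}$.
We choose $f_0\in{\mathcal E}$ by the condition
$$
\cP f_0=-\sum_{i=0}^\infty\cM^{-i-1}\cP g_i,
$$
and define $\cT F:=\phi$. Then
$$
f_j=\cM^j(1-\cP)f_0+\sum_{i<j}\cM^{j-1-i}(1-\cP)g_i-\sum_{i\ge j}\cM^{j-1-i}\cP g_i.
$$
It follows from \eqref{eq:5.3} that $\|f_j\|\le C\delta^{j\sigma}$.
Since ${\mathcal E}$ is finite-dimensional, we also have $\|f_0\|_{C^5}\le C$.
By Theorem~\ref{Theorem:4.1} and \eqref{eq:5.4},
\begin{equation}
\label{eq:5.5}
|\partial_x^\alpha\phi_j(x,t)|\le C\delta^{j\sigma}(t+1)^{-\frac{|\alpha|}4}\jx^{1-\frac38|\alpha|},
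\qquad-1<t\le-\delta^{\frac52},\ |\alpha|\le3.
\end{equation}

\noindent
\emph{Step 3: estimates up to the rupture time.}
We claim that
\begin{equation}
\label{eq:5.6}
|\phi|\le C\rho^\sigma\quad\mbox{in}\quad\R^2\times[-1,0).
\end{equation}
We have $\cL_\infty(\chi\phi_j)=\chi F_j+[\cL,\chi]\phi_j$, and $|\chi F_j|\le\delta^{j\sigma}$.
On the interval $-\delta^{5i/2}<t\le-\delta^{5(i+1)/2}$, we write
$\phi_j(x,t)=\phi_{j+i}(\delta^{-i}x,\delta^{-5i/2}t)$ and use \eqref{eq:5.5}.
For $1\le|x|\le2$ and $|\alpha|\le3$ this gives
$$
|\partial_x^\alpha\phi_j(x,t)|\le C\delta^{(j+i)\sigma}\,\delta^{-i(1+\frac58|\alpha|)}
\big(\delta^{-\frac52i}t+1\big)^{-\frac34}.
$$
Since $\sigma>3/8$, we obtain
$$
\int_{-1}^0\big\|[\cL,\chi]\phi_j(t)\big\|_{L^\infty}\,dt
\le C\delta^{j\sigma}\sum_{i=0}^\infty\delta^{i(\sigma-\frac{23}8+\frac52)}\le C\delta^{j\sigma}.
$$
Now Theorem~\ref{Theorem:4.1} for $\cL_\infty$ yields
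$$
|\chi\phi_j(t)|\le CS_K(t+1)|f_j|+C\delta^{j\sigma},\qquad-1<t<0.
$$
Recalling that $f_0$ is bounded, we conclude that
\begin{equation}
\label{eq:5.7}
|\phi_j|\le C\delta^{j\sigma}\jx\quad\mbox{and}\quad|\phi|\le C
\qquad\mbox{for}\quad|x|\ge2,\ -1\le t<0.
\end{equation}
This proves \eqref{eq:5.6} for $|x|\ge2$.

If $|x|<2$, let $j\ge0$ be the largest integer with $|x|<2\delta^j$ and $|t|\le\delta^{5j/2}$.
Then $\rho(x,t)\ge\delta^{j+1}$.
If $|t|>\delta^{5(j+1)/2}$, then \eqref{eq:5.5} gives $|\phi(x,t)|\le C\delta^{j\sigma}$.
Otherwise $2\le\delta^{-j-1}|x|<2/\delta$, and \eqref{eq:5.7} for $\phi_{j+1}$ gives the same bound.
Thus \eqref{eq:5.6} holds.

Finally, we rescale around a point $(x_0,t_0)$ as in Section~2.3.
By \eqref{eq:4.1} and \eqref{eq:4.2}, the rescaled operator is admissible in $B(0,1/2)\times[-2,0]$,
uniformly in $(x_0,t_0)$.
If this cylinder reaches the initial time, the rescaled initial value vanishes in $B(0,1/2)$ unless $\rho_0\asymp1$.
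Hence (P2) and \eqref{eq:5.6} give $|\widetilde\phi|_{4;Q_0}\le C\rho_0^\sigma$,
that is, $\|\phi\|_X\le C$. Proposition~\ref{Proposition:5.1} is proved.
$\Box$

\subsection{The nonlinear problem}
{\bf Proof of Theorem~\ref{Theorem:1.2}.}
The transformation~\eqref{eq:1.2} leaves $\overline h$ and $A|x|^{1/2}$ invariant.
So we may assume that $L>14$ and that $g=A|x|^{1/2}$ in $B(0,7)$.
We work on the time interval $[-T,0)$ and translate in time at the end.Let $\sigma$ be as in Proposition~\ref{Proposition:5.1}, and set $X:=X(\T,T)$ and $Y:=Y(\T,T)$.
Let $\zeta_i\in C_0^\infty(B(0,i+1))$ be equal to $1$ in $B(0,i)$.
All constants below are independent of small $T$.
\vspace{3pt}

\noindent
\emph{Step 1: an approximate solution.}
By \eqref{eq:3.4}, the function $e:=\cA(g)$ vanishes for $0<|x|<7$.
It therefore extends to a smooth function on $\T$. Set
$$
h_0:=g+\zeta_5\big(\overline h-A|x|^{\frac12}\big)-(t+T)e,\qquad F_0:=\partial_th_0+\cA(h_0).
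$$
Then $h_0=\overline h$ in $B(0,5)$, and $h_0$ satisfies the estimates \eqref{eq:4.1} on $\T\times[-T,0)$.

We have $F_0=0$ for $|x|\le5$.
For $5\le|x|\le6$, all derivatives of $F_0$ vanish faster than any power of $|t|$.
For $|x|\ge6$ we have $F_0=\cA(g-(t+T)e)-\cA(g)$.
Hence $|F_0|+|\nabla F_0|\le CT$ and $|\partial_tF_0|\le C$, so that
\begin{equation}
\label{eq:5.8}
\|F_0\|_Y\le CT^{\frac78}.
\end{equation}

Let $\cL_0$ be the linearization of \eqref{eq:1.1} at $h_0$, and write
$$
\partial_t(h_0+\phi)+\cA(h_0+\phi)=F_0+\cL_0\phi+{\mathcal Q}(\phi).
$$
On each cylinder $Q_0$, the function $\rho_0^{-1/2}\widetilde h_0$ is bounded in $|\cdot|_4$ and bounded away from zero.
Moreover, $|\rho_0^{-1/2}\widetilde\phi|_{4;Q_0}\le\rho_0^{\sigma-1/2}\|\phi\|_X$.
Now $\sigma>1/2$, and $\rho_0$ is bounded on $\T$.
The invariance \eqref{eq:1.2} and Taylor's formula therefore give ${\mathcal Q}(0)=0$ and
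\begin{equation}
\label{eq:5.9}
\|{\mathcal Q}(\phi)-{\mathcal Q}(\phi')\|_Y\le C\big(\|\phi\|_X+\|\phi'\|_X\big)\|\phi-\phi'\|_X
\end{equation}
for $\phi$ and $\phi'$ in a fixed small ball of $X$.
\vspace{3pt}

\noindent
\emph{Step 2: an approximate inverse of $\cL_0$.}
For $F\in Y$, regard $\zeta_2F$ as a function on $\R^2$ supported in $B(0,3)$, and set $\phi_{\rm in}:=\cT(\zeta_2F)$.
The operator $\chi_0\cL_0+(1-\chi_0)(\partial_t+\Delta^2)$ is admissible on $\T\times[-T,0)$, uniformly in $T$.
Let $\phi_{\rm out}$ be the solution given by (P3) for this operator and the right-hand side $(1-\zeta_2)F$.
Define
$$
\cT_0F:=\zeta_3\phi_{\rm in}+(1-\zeta_1)\phi_{\rm out}.
$$
Then $\|\cT_0F\|_X\le C\|F\|_Y$.
Since $\cL_0=\cL$ in $B(0,5)$, $\zeta_3\zeta_2=\zeta_2$ and $\zeta_1(1-\zeta_2)=0$, we have
$$
\cL_0\cT_0F=F+{\mathcal R}F,\qquad
{\mathcal R}F:=[\cL_0,\zeta_3]\phi_{\rm in}-[\cL_0,\zeta_1]\phi_{\rm out}.
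$$
The commutators are of third order and are supported in $1\le|x|\le4$.
If $R_0T^{2/5}<1/2$, then $\phi_{\rm in}$ and $\phi_{\rm out}$ vanish near this annulus at $t=-T$.
Hence \eqref{eq:2.1} gives
\begin{equation}
\label{eq:5.10}
\|{\mathcal R}F\|_Y\le CT^{\frac18}\|F\|_Y.
\end{equation}

\noindent
\emph{Step 3: conclusion.}
The function $h:=h_0+\cT_0F$ solves \eqref{eq:1.1} if
$$
F=-F_0-{\mathcal R}F-{\mathcal Q}(\cT_0F).
$$
By \eqref{eq:5.8}, \eqref{eq:5.9} and \eqref{eq:5.10}, for small $T$ the right-hand side is a contraction
of a ball in $Y$ centered at $0$ with radius $CT^{7/8}$.
Its fixed point gives a solution $h$ with
\begin{equation}
\label{eq:5.11}
\|h-h_0\|_X\le CT^{\frac78}.
\end{equation}
Since $h_0\asymp\rho^{1/2}$, $\sigma>1/2$ and $h_0=\overline h$ in $B(0,5)$, assertions~(a) and (b) follow.
By Proposition~\ref{Proposition:5.1}, the initial value $h(\cdot,-T)$ is smooth.
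As $h$ is positive, it is smooth in $\T\times[-T,0)$ by parabolic regularity.

By \eqref{eq:1.6} we have $H-A|y|^{1/2}\in W^{1,2}(\R^2)$.
Scaling then gives $\|h_0(\cdot,-T)-g\|_{W^{1,2}(\T)}\le CT^{1/5}$.
This together with \eqref{eq:5.11} and $|x|^{\sigma-1}\in L^2(\T)$ proves assertion~(c).

It remains to prove \eqref{eq:1.7}.
By (a) and \eqref{eq:4.1}, the minima of $h(\cdot,t)$ and $\overline h(\cdot,t)$ are attained where $\rho\le C|t|^{2/5}$.
In this region $h/\overline h\to1$ as $t\to0$, by (b). This gives the first limit.
For $x\ne0$, the derivative $\partial_th(x,t)$ is bounded as $t\to0$, by \eqref{eq:5.11}.
So the second limit exists, and it has the stated form by (b) and \eqref{eq:1.6}.
This completes the proof of Theorem~\ref{Theorem:1.2}.
$\Box$
\vspace{5pt}

\noindent
{\bf Proof of Corollary~\ref{Corollary:1.1}.}
Let $g_1\in C^\infty(\T)$ be positive, and let $H$ and $A$ be given by Theorem~\ref{Theorem:1.1}.
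Points have zero capacity in two dimensions.
Hence for small $\epsilon>0$ there exists $\eta\in C_0^\infty(B(0,\epsilon))$ such that
$0\le\eta\le1$, $\eta=1$ near the origin and $\|\nabla\eta\|_{L^2}\le\epsilon$.
The function
$$
g:=(1-\eta)g_1+\eta A|x|^{\frac12}
$$
satisfies the assumption of Theorem~\ref{Theorem:1.2}, and $g\to g_1$ in $W^{1,2}(\T)$ as $\epsilon\to0$.
The corollary now follows from assertion~(c) of Theorem~\ref{Theorem:1.2} and \eqref{eq:1.7},
by taking $T$ small for each $\epsilon$.
$\Box$

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{BB}
P. Biernat and P. Bizo\'n,
Shrinkers, expanders, and the unique continuation beyond generic blowup in the heat flow for harmonic maps between spheres,
Nonlinearity {\bf 24} (2011), 2211--2228.

\bibitem{BQ}
C. J. Budd and Y.-W. Qi,
The existence of bounded solutions of a semilinear elliptic equation,
J. Differential Equations {\bf 82} (1989), 207--218.

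\bibitem{CDKTW}
S. J. Chapman, M. C. Dallaston, S. Kalliadasis, P. H. Trinh and T. P. Witelski,
The role of exponential asymptotics and complex singularities in self-similarity, transitions, and branch merging of nonlinear dynamics,
Phys. D {\bf 453} (2023), 133802.

\bibitem{CD}
K.-S. Chou and S.-Z. Du,
Estimates on the Hausdorff dimension of the rupture set of a thin film,
SIAM J. Math. Anal. {\bf 40} (2008), 790--823.

\bibitem{CK}
K.-S. Chou and Y.-C. Kwong,
Finite time rupture for thin films under van der Waals forces,
Nonlinearity {\bf 20} (2007), 299--317.

\bibitem{CRS}
C. Collot, P. Rapha\"el and J. Szeftel,
On the stability of type I blow up for the energy super critical heat equation,
Mem. Amer. Math. Soc. {\bf 260} (2019), no.~1255.

\bibitem{DTZFK}
M. C. Dallaston, D. Tseluiko, Z. Zheng, M. A. Fontelos and S. Kalliadasis,
Self-similar finite-time singularity formation in degenerate parabolic equations arising in thin-film flows,
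Nonlinearity {\bf 30} (2017), 2647--2666.

\bibitem{EF}
J. Eggers and M. A. Fontelos,
The role of self-similarity in singularities of partial differential equations,
Nonlinearity {\bf 22} (2009), R1--R44.

\bibitem{E}
S. D. Eidelman, {\it Parabolic Systems}, North-Holland, Amsterdam, 1969.

\bibitem{F}
A. Friedman, {\it Partial Differential Equations of Parabolic Type}, Prentice-Hall, Englewood Cliffs, 1964.

\bibitem{GP}
V. A. Galaktionov and S. I. Pohozaev,
Existence and blow-up for higher-order semilinear parabolic equations: majorizing order-preserving operators,
Indiana Univ. Math. J. {\bf 51} (2002), 1321--1338.

\bibitem{GNZ}
T.-E. Ghoul, V. T. Nguyen and H. Zaag,
Construction of type I blowup solutions for a higher order semilinear parabolic equation,
arXiv:1805.06616.

\bibitem{IKO}
K. Ishige, T. Kawakami and S. Okabe,
Existence of solutions for a higher-order semilinear parabolic equation with singular initial data,
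Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 37} (2020), 1185--1209.

\bibitem{IKO2}
K. Ishige, T. Kawakami and S. Okabe,
Existence of solutions to nonlinear parabolic equations via majorant integral kernel,
Nonlinear Anal. {\bf 223} (2022), 113025.

\bibitem{JN}
H. Jiang and W.-M. Ni,
On steady states of van der Waals force driven thin film equations,
European J. Appl. Math. {\bf 18} (2007), 153--180.

\bibitem{JL}
D. D. Joseph and T. S. Lundgren,
Quasilinear Dirichlet problems driven by positive sources,
Arch. Rational Mech. Anal. {\bf 49} (1973), 241--269.

\bibitem{LZ}
T.-K. Lee and X. Zhao,
Closed mean curvature flows with asymptotically conical singularities,
preprint, 2024.

\bibitem{So}
V. A. Solonnikov,
On boundary value problems for linear parabolic systems of differential equations of general form,
Proc. Steklov Inst. Math. {\bf 83} (1965).

\bibitem{Sto}
M. Stolarski,
Closed Ricci flows with singularities modeled on asymptotically conical shrinkers,
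preprint, 2022.

\bibitem{Troy}
W. C. Troy,
The existence of bounded solutions of a semilinear heat equation,
SIAM J. Math. Anal. {\bf 18} (1987), 332--336.

\bibitem{TBT}
D. Tseluiko, J. Baxter and U. Thiele,
A homotopy continuation approach for analysing finite-time singularities in thin liquid films,
IMA J. Appl. Math. {\bf 78} (2013), 762--776.

\bibitem{WD}
M. B. Williams and S. H. Davis,
Nonlinear theory of film rupture,
J. Colloid Interface Sci. {\bf 90} (1982), 220--228.

\bibitem{WB1}
T. P. Witelski and A. J. Bernoff,
Stability of self-similar solutions for van der Waals driven thin film rupture,
Phys. Fluids {\bf 11} (1999), 2443--2445.

\bibitem{WB2}
T. P. Witelski and A. J. Bernoff,
Dynamics of three-dimensional thin film rupture,
Phys. D {\bf 147} (2000), 155--176.

\bibitem{ZL}
W. W. Zhang and J. R. Lister,
Similarity solutions for van der Waals rupture of a thin film on a solid substrate,
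Phys. Fluids {\bf 11} (1999), 2454--2462.

\end{thebibliography}

\end{document}
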